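\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}
\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\cA}{\mathcal A}\nc{\cC}{\mathcal C}\nc{\cF}{\mathcal F}\nc{\cG}{\mathcal G}
\nc{\cH}{\mathcal H}\nc{\cJ}{\mathcal J}\nc{\cK}{\mathcal K}\nc{\cL}{\mathcal L}
\nc{\cO}{\mathcal O}\nc{\cP}{\mathcal P}\nc{\cQ}{\mathcal Q}\nc{\cS}{\mathcal S}
\nc{\cU}{\mathcal U}\nc{\cV}{\mathcal V}\nc{\cW}{\mathcal W}\nc{\cY}{\mathcal Y}
\nc{\cZ}{\mathcal Z}\nc{\CC}{\mathbb C}\nc{\ZZ}{\mathbb Z}\nc{\LL}{\mathbb L}
\nc{\VV}{\mathbb V}\nc{\Gm}{\mathbb G_m}\nc{\uC}{\underline{\mathbb C}}
\nc{\gp}{\mathfrak p}\nc{\gq}{\mathfrak q}\nc{\gm}{\mathfrak m}
\nc{\Bun}{\on{Bun}}\nc{\LS}{\on{LS}}\nc{\GL}{\on{GL}}\nc{\Sp}{\on{Sp}}
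\nc{\D}{\on{D}}\nc{\Hom}{\on{Hom}}\nc{\RHom}{\on{RHom}}\nc{\Sym}{\on{Sym}}
\nc{\RG}{\on{R\Gamma}}\nc{\Ext}{{\mathcal E}xt}\nc{\Tot}{\on{Tot}}
\nc{\IndCoh}{\on{IndCoh}}\nc{\QCoh}{\on{QCoh}}\nc{\Nilp}{\mathrm{Nilp}}
\nc{\Eis}{\on{Eis}}\nc{\CT}{\on{CT}}\nc{\AI}{\on{AI}}\nc{\Sh}{\on{Sh}}
\nc{\Id}{\on{Id}}\nc{\Vac}{\on{Vac}}\nc{\Exp}{\on{Exp}}\nc{\ev}{\on{ev}}
\nc{\dimrel}{\on{dim.rel}}\nc{\colim}{\on*{colim}}\nc{\hook}{\hookrightarrow}

\begin{document}
\title{Linear periods for $\GL_{p+q}$ and Arthur induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the image of the period sheaf of $\GL_p\times\GL_q\subset\GL_{p+q}$ under the de Rham geometric Langlands equivalence, for all $p,q$ and over the whole stack of local systems. Up to normalization it is an $L$-sheaf of the form predicted by Ben-Zvi, Sakellaridis and Venkatesh, including in the non-tempered range $q\ge p+2$. We also identify the theta lifting from $\GL_m$ to $\GL_N$ with Arthur induction for all $m\le N$.
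\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\sssec{} Fix a smooth connected projective curve $X$ over $\CC$, of any genus $g$. Let $1\le p\le q$ and $N=p+q$. The linear period of a sheaf on $\Bun_N$ is its integral over $\Bun_p\times\Bun_q$. For $p=q$ and a cuspidal $\ell$-adic eigensheaf $\on{Aut}_E$, Lysenko expressed the left truncations of this period through symmetric powers of $\wedge^2E$ and $E$ (\cite{L1}, Theorems~2.1.2 and 2.2.2). This is a geometric form of \cite{FJ}.

We work with D-modules and determine the period functor itself, on all automorphic sheaves and for all $(p,q)$. It is corepresented by a period sheaf $\cP_{p,q}$, and we compute the image of $\cP_{p,q}$ under the Langlands equivalence of \cite{GLC}. The shape of the answer is predicted by (\cite{BZSV}, Conjecture~12.1.1). For $q\ge p+2$ it involves a nontrivial Arthur $\on{SL}_2$, and neither cuspidal sheaves nor Whittaker coefficients detect it.

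The local conjecture of \cite{BZSV} for these symmetric spaces is proved in \cite{CDMN}. For the global conjecture, Feng and Wang \cite{FW} treat the Tate period, and the Hecke period of $\GL_2$ up to an extension class. Chen and Wang \cite{CW} treat the Gross--Prasad period over a component of the irreducible locus. I know of no earlier global geometric result for non-tempered linear periods.

\sssec{} Here is an outline. The sheaf $\cP_{p,q}$ is the theta lift of the Shalika sheaf $\Sh_p$ on $\Bun_{2p}$. For representations, this link between the two periods is due to Gan \cite{Gan}. The proof has two main steps.

\medskip\noindent
{\scshape Step 1} identifies the theta lifting with Arthur induction. Its compatibility with Hecke functors is known from \cite{L2}, and for $(\GL_m,\GL_{m+1})$ the identification was proposed in \cite{LL}. We write Arthur induction as a colimit of functors whose kernels converge to the theta kernel on each quasi-compact open substack. Whatever the transition maps are, such a colimit is a direct summand of the theta kernel. The latter is indecomposable on each component.

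\medskip\noindent
{\scshape Step 2} identifies $\Sh_p$ with the dualizing complex of the stack of symplectic local systems. Modulo anti-tempered sheaves we use the unfolding of Jacquet and Shalika \cite{JS} and let the degree of an auxiliary section grow, as in (\cite{L1}, Section~5). The anti-tempered part is then controlled by a semismallness estimate.

\medskip
We do not compute two normalizing constants, a global shift and a twist by a power of a theta characteristic. We do not treat positive characteristic.

\sssec{Organization} The theorems are stated in Section~\ref{S_main}. Sections~\ref{S_crit} and \ref{S_AI} prepare the automorphic and the spectral side. Steps 1 and 2 occupy Sections~\ref{S_theta} and \ref{S_Sh}, and Section~\ref{S_end} concludes.

\ssec{Notation}

\sssec{} Fix $x\in X$ and a square root of the canonical bundle $\Omega$. Let $\D(\cY)$ be the DG category of D-modules on $\cY$, with the perverse t-structure. We call an object \emph{holonomic} if it is bounded holonomic over each quasi-compact open substack. Write $\uC$ for the constant sheaf and $\psi$ for pull-backs of the exponential D-module. Integration means $!$-direct image.

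For vector bundles $A,B$ let $\chi(A,B)$ be the Euler characteristic of $\RHom(A,B)$. The stack $\Ext(A,B)$ of extensions has dimension $-\chi(A,B)=\chi(B,A\Omega)$. Consider $\psi(\langle e,\xi\rangle)$ for $e\in\Ext(A,B)$ and $\xi\in\Hom(B,A\Omega)$. Its integral over either variable is the $!$-image of $\uC[2\chi(A,B)]$ under the zero section in the other variable. We call this \emph{orthogonality}.

\sssec{} Let $\LS_n$ be the derived stack of de Rham local systems $E$ of rank $n$. The de Rham cohomology $\RG(E)$ is placed in degrees $0,1,2$. For ind-coherent sheaves we follow \cite{AG,GR}. Let $\Psi$ and $\Psi_0$ be the right adjoints to the inclusions of $\IndCoh_{\Nilp}$ and of $\QCoh$ in $\IndCoh$. The functor $\Psi_0$ is t-exact and is an equivalence on bounded below objects. So
\begin{equation}\label{eq_bdd}
\Hom(\cF,\cL)=\Hom(\Psi_0\cF,\Psi_0\cL)\quad\text{if $\cL$ is bounded below.}
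\end{equation}

Let $J$ be the Picard scheme of $X$, and $J^\natural$ the smooth classical stack of rank one local systems $\eta$. We identify $\D(J)$ with $\QCoh(J^\natural)$ by the Laumon--Rothstein transform, under which translation by $\cO(y)$ is tensoring by $\eta_y^{-1}$. Functors are extended by the identity on these factors.

A \emph{twist} is the operation of tensoring bundles by a power of $\Omega^{1/2}$. Its spectral counterpart is tensoring by a power of the Deligne pairing $\langle\det E,\Omega^{1/2}\rangle$, and $\det\RG(E)$ is such a power. A \emph{constant} may depend on $X$ and on ranks, but not on degrees. The sign $\approx$ means an isomorphism up to constant shifts and constant twists.

\sssec{} We use the following known results.

\smallskip\noindent
(L1) There is an equivalence $\LL:\D(\Bun_n)\to\IndCoh_{\Nilp}(\LS_n)$ \cite{GLC}. It intertwines Hecke functors, with moving points, and tensoring by tautological bundles. It sends the vacuum Poincar\'e sheaf to $\cO$, up to $\approx$. We normalize it so that upper modifications of length one correspond to $E^*$. By \cite{La}, the constant sheaf on upper modifications of length $j$, shifted by $[j(n+1)]$, then corresponds to $\Sym^j(\RG(E^*)[2])$. We often omit $\LL$.

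\smallskip\noindent
(L2) Up to $\approx$, the equivalence intertwines $\Eis_!=\gp_!\gq^*[\dimrel\gq]$ with the spectral Eisenstein series (\cite{GLC}, III, Theorem~14.2.2). The right adjoint of $\Eis_!$ is the $!$-constant term for the opposite parabolic \cite{DG2}.

In particular, let $\gp,\gq$ send $(0\to E'\to E\to\kappa\to0)$, with $\kappa$ of rank one, to $E$ and $E'$. Define functors on all of $\IndCoh$ by
$$
\Eis_k(\cF)=\gp_*(\gq^!\cF\otimes\kappa_x^k),\qquad \CT_k(\cG)=\gq_*(\gp^!\cG\otimes\kappa_x^k).
$$
The first preserves $\IndCoh_{\Nilp}$, and by adjunction $\Psi\CT_k=\Psi\CT_k\Psi$. Up to $\approx$, the functor $\Eis_k$ is integration over the sequences $0\to V\to V^+\to A\to0$ with $A=\cO(-kx)$, shifted by $[-\chi(A,V)]$. The functor $\Psi\CT_k$ is the $!$-fibre at $A=\cO(kx)$ of the integral over the sequences $0\to A\to M^+\to M\to0$, shifted by $[-\chi(M,A)]$.

\smallskip\noindent
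(L3) Objects killed by $\Psi_0\LL$ are called \emph{anti-tempered}. By derived Satake \cite{BF}, perfect $\GL_n$-equivariant modules over $S=\Sym(\mathfrak{gl}_n[-2])$ act on $\D(\Bun_n)$ at $x$. Those supported at the origin kill anti-tempered objects (\cite{GLC}, I, Section~5). For $n\ge2$ the constant sheaf is anti-tempered \cite{Be}.

\smallskip\noindent
(L4) The assignment $F\mapsto(\Id\otimes F)(\Delta_!\uC)$ is an equivalence from continuous functors $\D(\Bun_m)\to\D(\Bun_N)$ to $\D(\Bun_m\times\Bun_N)$ \cite{G3}. We call this object the \emph{kernel} of $F$. Hecke functors, $\Eis_!$, the $!$-constant term on a given component \cite{DG2}, and $\RG_c(\Bun_n,-)$ (\cite{G2}, Section~4.3) are defined on all D-modules and have continuous right adjoints. By adjunction, they act on holonomic objects with parameters by the usual formulas.

\section{Main results}\label{S_main}

\ssec{Arthur induction}

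\sssec{} We recall the spectral exponential sheaf of \cite{BZSV} in equivariant form. Let $\lambda$ be the tautological line over $B\Gm$. Let $\delta$ be the direct image of $\omega_{B\Gm}$ under the zero section of the derived stack $\Tot(\lambda[-1])$. Its endomorphism algebra over $B\Gm$ is $\Sym(\lambda[-2])$. The generator gives the maps in
$$
\exp=\colim(\delta\to\delta\otimes\lambda^{-1}[2]\to\delta\otimes\lambda^{-2}[4]\to\cdots)\in\IndCoh(\Tot(\lambda[-1])).
$$
Thus $\exp\otimes\lambda\cong\exp[2]$, and the $!$-restriction of $\exp$ to the zero section is $\omega\otimes\bigoplus_{j\in\ZZ}\lambda^j[-2j]$.

\sssec{} Let $1\le m\le N$ and $r=N-m$. For $r\ge1$ let $\cZ_{m,N}$ be the derived stack classifying:
\begin{itemize}
\item lines $\ell_1,\ldots,\ell_r$, viewed as constant local systems, and $E'\in\LS_m$;
\item $E\in\LS_N$ with a flag $0=E_0\subset\cdots\subset E_{r-1}\subset E$;
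\item isomorphisms $E_i/E_{i-1}\cong\ell_i$ for $i<r$, and $E/E_{r-1}\cong\ell_r\oplus E'$.
\end{itemize}
For $i<r$ such a point gives an extension of $\ell_{i+1}$ by $\ell_i$. Applying the trace $\RG(\CC)[1]\to\CC[-1]$ to its class gives $\ev_i:\cZ_{m,N}\to\Tot(\lambda[-1])$, with $\lambda=\ell_i\ell_{i+1}^{-1}$. For $r=0$ let $\cZ_{m,m}$ classify $E=E'$, a line $\ell_0$ and a morphism $\sigma:E'\to\ell_0$.

Let $\Exp$ be the $!$-tensor product of the $\ev_i^!\exp$; for $r\le1$ it is the dualizing complex. Let $\alpha,\beta$ send a point of $\cZ_{m,N}$ to $E'$ and $E$. Define $\AI_{m,N}:\IndCoh(\LS_m)\to\IndCoh(\LS_N)$ as the direct sum over $d\in\ZZ$ of
$$
\AI^d_{m,N}(\cF)=\beta_*\big((\alpha^!\cF\otimes^!\Exp)\otimes\ell_r^d\big)[(r-1)d].
$$
For $r=1$ we get $\AI_{m,m+1}\approx\iota_*$, where $\iota(E')=\CC\oplus E'$. On the automorphic side, $\AI^d$ lowers degrees by $d$, up to a constant.

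\ssec{Linear periods}

\sssec{} Let $\cP_{p,q}\in\D(\Bun_N\times J)$ be the $!$-image of $\uC$ under
$$
\nu:\Bun_p\times\Bun_q\to\Bun_N\times J,\qquad(L_1,L_2)\mapsto(L_1\oplus L_2,\det L_1).
$$
So $\RHom(\cP_{p,q},\cF)=\RG(\Bun_p\times\Bun_q,\nu^!\cF)$ is the period of $\cF$.

Let $\LS^{\Sp}_{2p}$ classify $(E,\eta)\in\LS_{2p}\times J^\natural$ with a nondegenerate horizontal section of $\wedge^2E\otimes\eta$. This stack is quasi-smooth, and affine over $\LS_{2p}\times J^\natural$. Its dualizing complex is a shift of $\cO$, since $\det\RG(\mathfrak{sp}_E)$ is trivial. Let $\cL^{\Sp}_p$ be the direct image of this dualizing complex, and set
$$
\cL_{p,q}=\Psi\AI_{2p,N}(\cL_p^{\Sp})\in\IndCoh_{\Nilp}(\LS_N\times J^\natural).
$$

\begin{Thm}\label{Th_main}
For all $1\le p\le q$ there are integers $a,c$ such that
$$
\LL(\cP_{p,q})\cong\cL_{p,q}\otimes\langle\eta,\Omega^{1/2}\rangle^{a}[c].
$$
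\end{Thm}

\sssec{} Integrating over $J$ amounts to taking $\eta$ trivial, which removes the twist. For $q=p$ the right hand side becomes the $L$-sheaf of $\GL_{2p}\times^{\Sp_{2p}}\mathbb A^{2p}$. For $q>p$ it becomes the $L$-sheaf of $\GL_N/(\Sp_{2p}\ltimes U)$ with its additive character, where $U$ is the unipotent radical of the parabolic of type $(1^{q-p-1},2p+1)$. The shifts in $\AI^d$ are the shearing. This is the conjecture of \cite{BZSV} for this twisted polarization of the dual variety, up to one shift. We do not compare different polarizations.

\sssec{Relation with \cite{L1}} By (\ref{eq_bdd}), the period of the eigensheaf attached to the skyscraper at any point $(E,\eta)$ is, up to the shift, dual to the fibre of $\Psi_0\cL_{p,q}$ there. Take $p=q$ and $E$ irreducible, and set $F=\wedge^2E^*\otimes\eta^{-1}$. The fibre vanishes unless $H^0(F)\neq0$. In that case its part with fixed $\deg L_1$ is, up to a shift,
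$$
\Big(\bigoplus\nolimits_j\wedge^jH^1(E^*)\Big)\otimes\Sym\big(H^1(F)[1]\oplus H^0(F)[2]\big).
$$
The two factors come from the derived fibres of $\cZ_{2p,2p}$ and $\LS^{\Sp}_{2p}$. The second one is the limit of $\RG(X^{(d)},F^{(d)})[2d]$ as $d\to\infty$. So we obtain the de Rham, untruncated form of the formula of \cite{L1}.

\ssec{Other results}

\sssec{} Let $\cH$ classify $V\in\Bun_m$, $M\in\Bun_N$ and $f:V\to M$. Let $\Theta_{m,N}$ be the $!$-image of $\uC[\chi(V,M)]$ under $\cH\to\Bun_m\times\Bun_N$. The theta lifting $F_{m,N}$ is the functor with kernel $\Theta_{m,N}$. It commutes with twists.

\begin{Thm}\label{Th_theta}
For $1\le m\le N$ one has $\LL\circ F_{m,N}\approx\Psi\circ\AI_{m,N}\circ\LL$.
\end{Thm}

Let $\cS_p$ classify $L\in\Bun_p$ with an extension $0\to L\to V\to L\Omega^{-1}\to0$. It is smooth of dimension $0$. The trace of the extension class defines $\psi$ on $\cS_p$. Let $\Sh_p$ be its $!$-image under $(V,\det L):\cS_p\to\Bun_{2p}\times J$.

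\begin{Thm}\label{Th_Sh}
One has $\LL(\Sh_p)\approx\Psi(\cL_p^{\Sp})$.
\end{Thm}

\section{Two criteria}\label{S_crit}

\ssec{Complete objects}

\sssec{} Call $\cP\in\D(\cY\times\Bun_n)$ \emph{complete} if $\RHom(\cA,\cP)=0$ for every $\cA$ that is anti-tempered along $\Bun_n$. Since $\Psi_0$ has a fully faithful left adjoint, it is fully faithful on complete objects. If $\cL$ is bounded below, then $\Psi\cL$ is complete by (\ref{eq_bdd}). Let $H$ be the Hecke functor attached to $E_x^*$.

\begin{Lm}\label{Lm_complete}
If there is $c$ such that $H^a\cP\in\D^{\ge c}$ for all $a\ge0$, then $\cP$ is complete.
\end{Lm}
\begin{proof}
The determinant acts by a t-exact automorphism. So $(S\otimes R)\star\cP\in\D^{\ge c}$ for every representation $R$. Let $\gm\subset S$ be the augmentation ideal. The ideal $\gm^j$ has a finite equivariant linear resolution, with $i$-th term $S\otimes R_i[-2j-2i]$. Hence $\gm^j\star\cP\in\D^{\ge c+2j}$, and $\lim_j\gm^j\star\cP=0$.

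If $\cA$ is anti-tempered, the dual of $S/\gm^j$ kills it by (L3). So the map $\RHom(\cA,\gm^j\star\cP)\to\RHom(\cA,\cP)$ is an isomorphism for all $j$. Pass to the limit.
\end{proof}

The first part of the next statement is a global form of Nadler's exactness theorem for quasi-split real groups \cite{N}. The inequality in its proof is the temperedness condition of \cite{BK}.

\begin{Pp}\label{Pp_complete}
The sheaves $\cP_{p,p+1}$ and $\Theta_{m,m+1}$ are complete, the latter along $\Bun_{m+1}$.
\end{Pp}
\begin{proof}
1) Let $q=p+1$. Let $\tilde\cY$ classify chains $L_1\oplus L_2=M_0\subset\cdots\subset M_a=M$ of length one modifications at $x$. It is smooth of dimension $b+a(N-1)$, where $b=\dim(\Bun_p\times\Bun_q)$. Let $\cY$ classify $M$ with a map $M\to M(ax)$; it is affine over $\Bun_N$. The projector onto $L_1$ and $\det L_1$ define a proper map $\tilde\cY\to\cY\times J$. The $!$-image under an affine map is left exact. So by Lemma~\ref{Lm_complete} it suffices to show that this proper map is semismall.

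A point of $\tilde\cY\times_\cY\tilde\cY$ consists of $(L_1,L_2)$, a modification of this pair at $x$ of some type $\mu\in\ZZ^p\times\ZZ^q$, and a chain of $2a$ minuscule modifications joining the two direct sums. Let $s$ be the sum of $|\mu_i-\mu_j|$ over unordered pairs in the same block, and $s'$ the sum over pairs in different blocks. By semismallness of convolution \cite{MV}, the locus of type $\mu$ has dimension at most $b+s+a(N-1)-(s+s')/2$.

So we need $s\le s'$. Decomposing $\mu$ into level sets, we may assume that its entries are $0$ or $1$, with $u$ and $v$ ones in the two blocks. Then $s'-s=(u-v)(u-v+1)\ge0$.

\smallskip
2) Let $N=m+1$ and $B=\Bun_m\times\Bun_N$. The complex $H^a\Theta_{m,N}$ is the image of $\uC[\chi(V,M)]$ from the stack of chains $M_0\subset\cdots\subset M_a=M$ with a map $V\to M_0$. The map from this stack to $\cH$ is a base change of the proper map
$$
h:\{M_\bullet,\ \bar f:V\to M_0/M(-ax)\}\to\{\bar f:V\to M/M(-ax)\}.
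$$
Both sides are smooth over $B$ of relative dimension $amN$.

Suppose $\bar f$ has elementary divisors $a\ge\mu_1\ge\cdots\ge\mu_m\ge0$, and set $\mu_0=a$. Its orbit has codimension $\sum_{i\ge0,j\ge1}\min(\mu_i,\mu_j)=2\sum j\mu_j$. The fibre of $h$ is dominated by the Springer fibre of $\on{coker}\bar f$. This module has type $(\mu_0,\ldots,\mu_m)$, so the fibre has dimension at most $\sum j\mu_j$. Thus $h$ is semismall.

Locally on $B$, pick a large divisor $D$ disjoint from $x$. Then $\Hom(V,M(D))$ is a vector bundle surjecting onto the target of $h$. The stack $\cH$ is cut out in it by $e=mN\deg D$ equations. By Artin's theorem, restriction to $\cH$ followed by $[-e]$ is left exact. As $\cH\to B$ is affine, $H^a\Theta_{m,N}\in\D^{\ge\dim B}$.
\end{proof}

\ssec{Direct summands}

\begin{Lm}\label{Lm_retract}
Let $K$ be holonomic on a component of $\Bun_m\times\Bun_N$, and let $K_1\to K_2\to\cdots$ be any sequence. Assume that for each quasi-compact open $U$ and each $c$ one has $\tau^{\ge c}K_k|_U\cong\tau^{\ge c}K|_U$ for $k\gg0$. Then $K'=\colim K_k$ is a direct summand of $K$.
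\end{Lm}
\begin{proof}
First work over one $U$. There $K'$ is the colimit of a sequence of copies of $K$, which we again denote $K_k$. The algebra $R=\on{End}(K)$ is finite-dimensional. The module $P=\colim\Hom(K,K_k)$ is flat, and is a quotient of one term of the sequence. So $P\cong eR$ for an idempotent $e$. A splitting of this quotient gives a map $eK\to K_k\to K'$. On cohomology it induces the isomorphisms $H^i(eK)=P\otimes_RH^i(K)=H^i(K')$.

Now exhaust the component by $U_1\subset U_2\subset\cdots$. Let $T_n$ be the finite-dimensional space of pairs $(u:K'\to K,\ v:K\to K')$ over $U_n$. Let $T_n'\subset T_n$ be the image of $T_{n'}$ for $n'\gg n$. The maps $T'_{n+1}\to T'_n$ are surjective. The pairs with $vu$ invertible form a nonempty Zariski open subset of $T_n'$.

All these data are defined over a countable subfield of $\CC$. Choosing coordinates algebraically independent over it, we get a point of $\lim T_n'$ lying in all the open subsets. By the Milnor sequence it lifts to global morphisms $u,v$.
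\end{proof}

\begin{Lm}\label{Lm_indec}
On each component of $\Bun_m\times\Bun_N$ the sheaf $\Theta_{m,N}$ is indecomposable.
\end{Lm}
\begin{proof}
The stalks are one-dimensional, so an idempotent $e$ acts at a point $y$ by a scalar $e(y)$. It suffices to show that $e(y)$ is constant along any connected scheme $Y$ of finite type mapping to the component.

Pull back to $Y\times B\Gm$, where $\Gm$ scales $V$, and drop the shift. We get a sheaf $K$ with a map $\rho:K\to\uC$, the restriction to $f=0$. The locus $f\ne0$ is a scheme of finite type. So the cone of $\rho$ is killed by some power $\hbar^n$ of the generator of $H^2(B\Gm)$. Hence $\hbar^n=\rho\varsigma$ for some $\varsigma:\uC[-2n]\to K$. The class $\rho e\varsigma\in H^{2n}(Y\times B\Gm)$ restricts to $e(y)\hbar^n$ on $y\times B\Gm$. Its coefficient of $\hbar^n$ lies in $H^0(Y)=\CC$.
\end{proof}

\section{Arthur induction as a colimit}\label{S_AI}

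\ssec{Spectral orthogonality}

\sssec{} Let $\VV$ classify a line $\ell'$, a local system $E''\in\LS_{m+1}$, and an extension $v$ of $E''$ by $\ell'$. It is the total space of $\cV=\RG(E''^*\otimes\ell')[1]$ over $\LS_{m+1}\times B\Gm$. Its zero section $z$ is affine. Let $\pi:Y\to\VV$ classify in addition a line $\ell$ and a morphism $s:\ell\to E''$. The pairing $\langle v,s\rangle$ defines $f:Y\to\Tot(\lambda[-1])$, with $\lambda=\ell'\ell^{-1}$.

\begin{Lm}\label{Lm_orth}
Up to a constant shift, $\pi_*f^!\exp\cong z_*(\omega\otimes\det\cV^{\vee})$.
\end{Lm}
\begin{proof}
On $\VV$ set $C=\on{Cone}(v:\cV^\vee\to\cO)$ and $\cU=C[-2]$. The derived zero fibre of $f$ is $\Tot(\cU\otimes\lambda)$ over $\VV\times B\Gm$. So $\pi_*f^!\exp=\colim T_j$, where $T_j$ is the direct image of $\omega\otimes\lambda^{-j}[2j]$ from this total space.

Locally write $\cU=[U_0\to U_1\to U_2]$, in degrees $0,1,2$. Up to a fixed shifted line bundle, $T_j$ is a bounded below complex with terms
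$$
\Sym^aU_0^*\otimes\wedge^bU_1\otimes\Sym^cU_2,\qquad b+c-a=j+\on{rk}U_0,
$$
in degrees $b+2c-2j=2a-b+2\on{rk}U_0$. These degrees are bounded below independently of $j$. So both sides of the lemma are bounded below, and we may compare them after applying $\Psi_0$.

Consider the open locus $s\ne0$. Up to a torus quotient, it is the stack of local systems for the group of matrices fixing $e_1$ and $e_2\bmod e_1$. There $f$ is induced by a surjection of this group onto $\mathbb G_a$. So $f$ is quasi-smooth there, and $f^!$ has bounded amplitude. Since $\exp$ lies in degrees $\le-n$ for every $n$, the contribution of this locus is killed by $\Psi_0$.

There remain the sections supported on $s=0$. They are distributions on the formal vector group of $\cU\otimes\lambda$, and contribute $\omega_\VV\otimes\Sym^j(\cU)[2j]=\omega_\VV\otimes\Sym^jC$ to $T_j$. The algebra $\Sym(\lambda[-2])$ of endomorphisms of $\delta$ is the algebra of distributions on the loop group $\Tot(\lambda[-2])$. This group acts on the zero fibre by translations, via $\cO[-2]\to\cU$. So the transition maps are multiplication by the section $\cO\to C$.

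The algebra $\colim\Sym^jC$ classifies retractions of $\cO\to C$, that is, null-homotopies of $v$. It is therefore $z_*\cO$. Finally, $z^*\omega_\VV$ is a shift of $\omega\otimes\det\cV^\vee$.
\end{proof}

\ssec{Changing the ranks}

\begin{Pp}\label{Pp_colim}
Let $r=N-m$. The following hold for functors on all of $\IndCoh(\LS_m)$.

\noindent
i) If $r\ge2$, then $\AI^d_{m,N}=\colim_kG_k$, where $G_k\approx\AI_{m+1,N}^{d-k+c}\circ\Eis_k[rk-d]$ and $c$ is a constant.

\noindent
ii) If $r\ge1$, then $\AI^d_{m,N-1}$ is a colimit over $k$ of shifts of $\CT_k\circ\AI^{d-k}_{m,N}$. For $r=1$ the shift is $[-d]$.
\end{Pp}
\begin{proof}
i) Let $\cW$ classify $E$ with a flag $E_1\subset\cdots\subset E_{r-1}$ with constant quotients $\ell_i$, and a sequence $0\to E'\to E''\to\kappa\to0$, where $E''=E/E_{r-1}$. The extension $E/E_{r-2}$ defines $\cW\to\VV$. The base change of $z$ to $\cW$ is the correspondence defining $\AI_{m+1,N}\circ\Eis_k$.

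By Lemma~\ref{Lm_orth} and the projection formula, we may replace this correspondence by $\cW\times_\VV Y$, with the extra factor $f^!\exp$. The line $\det\cV$ accounts for a twist and for $c$.

Write $\ell_r=\ell$. The composite $\ell_r\to E''_x\to\kappa_x$ is a section of $\kappa_x\ell_r^{-1}$. Where it is invertible, $E''=\ell_r\oplus E'$. This open locus is exactly $\cZ_{m,N}$, and $f=\ev_{r-1}$ on it. Direct image from this locus is the colimit under multiplication by the section.

In the presence of $f^!\exp$ we have $\ell_r\cong\ell_{r-1}[-2]$. So the $k$-th term involves
$$
\kappa_x^k\ell_r^{d-k}[(r-1)d]\cong\kappa_x^k\ell_{r-1}^{d-k}[(r-2)(d-k)][rk-d].
$$

ii) By base change, $\CT_k\circ\AI_{m,N}$ is computed on the stack of points of $\cZ_{m,N}$ with a quotient $E\to\kappa$. Invert the section $\ell_1\to\kappa_x$ in the same way.

For $r=1$ the open locus classifies surjections $(1,\sigma):\ell_1\oplus E'\to\ell_1$, whose kernel is $E'$. This is $\cZ_{m,m}$. For $r\ge2$ the open locus is $\cZ_{m,N-1}\times B\Gm$, with $\ell_1$ split off and $\ev_1=0$. Taking invariants under $\on{Aut}(\ell_1)$ leaves only the term $j=0$ of $\bigoplus\lambda^j[-2j]$.
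\end{proof}

\begin{Cor}\label{Cor_cons}
Let $\cF\in\IndCoh(\LS_m)$ satisfy $\Psi\AI_{m,N}\cF=0$. Then $\Psi\AI_{m,n}\cF=0$ for $m\le n\le N$, and $\Psi\cF=0$. The same holds with a factor $J^\natural$.
\end{Cor}
\begin{proof}
The first claim follows from Proposition~\ref{Pp_colim}~ii) and $\Psi\CT_k=\Psi\CT_k\Psi$. For $n=m$ it says that $\Psi\pi_*\pi^!\cF=0$, where now $\pi:\Tot\RG(E'^*)\to\LS_m$.

The zero section is cut out set-theoretically by $\sigma(x)\in E_x'^*$. So local cohomology along it is built by colimits from tensor products with vector bundles pulled back from $\LS_m$. As $\Psi$ is continuous and $\QCoh$-linear, we get $\Psi\hat\pi_*\hat\pi^!\cF=0$, where $\hat\pi$ is the restriction of $\pi$ to the formal completion. The counits for the zero section and for the ind-proper map $\hat\pi$ make $\cF$ a direct summand of $\hat\pi_*\hat\pi^!\cF$.
\end{proof}

\section{Proof of Theorem~\ref{Th_theta}}\label{S_theta}

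\ssec{The theta lifting as an integral}

\sssec{}\label{Ss_strata} Stratify a component of $\cH$ by the generic rank $s$ of $f$, and then by the degree of the zero divisor of $\wedge^sf$. Each stratum is a disjoint union of components of the stack classifying
$$
V\twoheadrightarrow V''\hook M'\subset M,
$$
where $V''$ and the subbundle $M'$ have rank $s$. So $\Theta_{m,N}$ is built by extensions and colimits from shifted kernels of the following compositions:
\begin{itemize}
\item the $!$-constant term to a component of $\Bun_{m-s}\times\Bun_s$;
\item $\RG_c$ along $\Bun_{m-s}$, followed by a Hecke functor;
\item the external product with $\uC$ on a component of $\Bun_{N-s}$, followed by $\Eis_!$.
\end{itemize}

\begin{Lm}\label{Lm_integral}
Let $h=(h_1,h_2):\cS\to\Bun_m\times J$, with $h_1$ schematic of finite type, and let $\cF=h_!\psi$. Then $F_{m,N}(\cF)$ is the integral of $\cF\otimes\Theta_{m,N}$ over $\Bun_m$.
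\end{Lm}
\begin{proof}
Let $F$ be a functor with ind-holonomic kernel $K$, and write $\cF\star K$ for the integral. The functor $R=h_{1*}(\psi^{-1}\otimes h_2^!(-))$ is continuous, and $\cF\star K$ corepresents $\Hom(K,(R\otimes\Id)(-))$.

Apply $\Id\otimes F$ to the unit $\Delta_!\uC\to(R\otimes\Id)\cF$. We get a map $\cF\star K\to F(\cF)$, natural in $K$. By adjunction it is invertible if $F$ has a continuous right adjoint. Both sides commute with colimits in $K$. The constant sheaf on $\Bun_{N-s}$ is a colimit of compact holonomic objects, namely shifted $!$-images of $\uC$ from smooth affine charts. So (L4) and Section~\ref{Ss_strata} give the claim.
\end{proof}

\begin{Lm}\label{Lm_Gan}
One has $F_{2p,p+q}(\Sh_p)\approx\cP_{p,q}$.
\end{Lm}
\begin{proof}
By Lemma~\ref{Lm_integral} we must integrate $\psi(\on{tr}e)[\chi(V,M)]$ over $(L,e)\in\cS_p$ and $f:V\to M$. To give $f$ is to give $a:L\to M$ and a splitting of $a_*e\in\Ext(L\Omega^{-1},M)$. By orthogonality, the splitting may be replaced by a variable $b:M\to L$, with total phase $\langle e,1-ba\rangle$. Integration over $e$ then imposes $ba=1$, that is, $M=L\oplus\ker b$. The total shift is $\chi(V,M)+2\chi(M,L)+2p^2(g-1)=-2pq(g-1)$.
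\end{proof}

\ssec{Comparison of kernels}

\sssec{} Let $K$ be the kernel of $\LL^{-1}\Psi\AI_{m,N}\LL$.

\begin{Lm}\label{Lm_all}
If $K$ is, up to $\approx$, a direct summand of $\Theta_{m,N}$, then $K\approx\Theta_{m,N}$.
\end{Lm}
\begin{proof}
Let $\Sigma\subset\ZZ^2$ be the set of $(\deg V,\deg M)$ where $K\ne0$, and $\epsilon$ its characteristic function. By Lemma~\ref{Lm_indec} we must show that $\Sigma=\ZZ^2$. It is nonempty by Corollary~\ref{Cor_cons}. On the component $(a,b)$ the stalks of $K$ have constant Euler characteristic $\pm\epsilon(a,b)$.

The functor $E_x\otimes\AI^d(-)$ has a filtration whose quotients are $\AI^d(E'_x\otimes-)$ and $r$ shifts of $\AI^{d+1}$. The same holds for $E_x^*$, with $\AI^{d-1}$. On kernels, the Hecke functors are integrals over $\mathbb P^{N-1}$ and $\mathbb P^{m-1}$. Taking Euler characteristics gives
$$
N\epsilon(a,b\pm1)\le m\,\epsilon(a\mp1,b)+r\,\epsilon(a,b).
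$$
Since $N=m+r$, the set $\Sigma$ is stable under $\pm(1,1)$, and under $\pm(0,1)$ if $r\ge1$.

For $r=0$ it remains to see that each $\Psi\AI^d$ is nonzero. The object $\AI^d_{m,m}(\omega)$ is bounded below. Its $!$-fibre at the trivial local system is a weight space of $\Gamma(\Tot\RG(\CC^m),\omega)$. All weights occur there, since $H^0$ and $H^2$ are nonzero.
\end{proof}

\sssec{The case $r=1$} The stack $\LS_m$ classifies sequences $E'\to E\to\kappa$ with a section $s$ of $E$ whose image in $\kappa_x$ is nonzero. Inverting this image, we get on $\QCoh$
$$
\iota_*\approx\bigoplus_d\colim_k\ \Sym^{k-d}(\RG(E^*)[2])\otimes\Eis_k(-).
$$
Let $F'$ be the functor on $\IndCoh_{\Nilp}$ given by the right hand side. Then $\Psi_0F'\approx\Psi_0\iota_*$.

Let $\Theta^\circ$ be the part of $\Theta_{m,N}$ coming from injective $f$. By (L1) and (L2), up to $\approx$, the kernel of the $k$-th functor is the image of $\uC[\chi(V,M)+2\chi(A,M/V)]$ from the stack of injections $V\hook M$, $A\hook M/V$. Here $A=\cO(-kx)$.

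Over a quasi-compact open and for $k\gg0$, the space $\Hom(A,M/V)$ is a vector bundle whose rank tends to infinity. The non-injective maps land in the torsion of $M/V$, so they form a family of bounded dimension. By Lemma~\ref{Lm_retract}, the kernel of $F'$ is a direct summand of $\Theta^\circ$, up to $\approx$.

The strata with $s<m$ have $N-s\ge2$. By (L2) and (L3) their functors have anti-tempered values. So $\Psi_0\iota_*$ is a direct summand of $\Psi_0F_{m,N}$, up to $\approx$.

Both $\Psi\iota_*$ and $F_{m,N}$ send a compact object $\cC$ to a complete one. For the first, $\iota_*\cC$ is bounded below. For the second, let $\cC^\vee$ be the compact object dual to $\cC$ under (L4). Then
$$
\RHom(\cA,F_{m,N}\cC)=\RHom(\cC^\vee\boxtimes\cA,\Theta_{m,N}),
$$
and Proposition~\ref{Pp_complete} applies. As $\Psi_0$ is fully faithful on complete objects, $\Psi\iota_*$ is a direct summand of $F_{m,N}$, up to $\approx$. Apply Lemma~\ref{Lm_all}.

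\sssec{The case $r\ge2$} We use induction on $r$ and Proposition~\ref{Pp_colim}~i). Precomposition with $\Eis_k$ acts on kernels by the transposed operation, as one checks on $\Delta_!\uC$. Up to $\approx$, this is the integral over $0\to V\to V^+\to A\to0$, shifted by $[-\chi(A,V)]$, followed by the $!$-fibre at $A=\cO(-kx)$.

Apply it to $\Theta_{m+1,N}$, with $(V,M)$ in a quasi-compact open and $k\gg0$. Given $f:V\to M$ and any $A$ of degree $-k$, the extensions $V^+$ with an extension of $f$ form the vector bundle stack $\Hom(A,M)/\Hom(A,V)$. So the result is
$$
\Theta_{m,N}[\chi(A,V)-\chi(A,M)]\approx\Theta_{m,N}[\deg V-\deg M-rk].
$$
This cancels the shift $[rk-d]$ of Proposition~\ref{Pp_colim}, up to a constant. Apply Lemmas~\ref{Lm_retract} and \ref{Lm_all}.

\sssec{The case $r=0$} Use Proposition~\ref{Pp_colim}~ii) and the case $r=1$. Given $f:V\to M$ and $A$ of degree $k\gg0$, the sequences $A\to M^+\to M$ with a lift of $f$ form the vector bundle stack $\Hom(V,A)/\Hom(M,A)$. So over a quasi-compact open, $\Psi\CT_k$ sends $\Theta_{m,m+1}$ to $\Theta_{m,m}[\deg V-\deg M]$, up to $\approx$. This cancels $[-d]$. Lemmas~\ref{Lm_retract} and \ref{Lm_all} finish the proof of Theorem~\ref{Th_theta}. \qed

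\section{Unfolding the Shalika sheaf}\label{S_Sh}

\noindent In this section $N=2p$. We prove the following by induction on $p$.

\begin{Pp}\label{Pp_coarse}
One has $\Psi_0\LL(\Sh_p)\approx\Psi_0\cL_p^{\Sp}$.
\end{Pp}

\ssec{Whittaker functors}

\sssec{} Let $\cQ_j$ classify $V\in\Bun_N$, a point of $J$, and nonzero maps
$$
t_i:\Omega^{(N-1)+\cdots+(N-i)}\to\wedge^iV,\qquad1\le i\le j,
$$
satisfying the Pl\"ucker relations. In $\cQ_{j,ex}$ we allow $t_j=0$. Write $\pi$ for the projections to $\Bun_N\times J$.

Gaitsgory defines Whittaker subcategories $\D^W$ of holonomic sheaves on these stacks, with no condition on $\cQ_1$. The factor $J$ is only a parameter. By (\cite{G1}, Theorem~5.1), direct image is a t-exact equivalence $\D^W(\cQ_{j+1,ex})\to\D^W(\cQ_j)$.

For $\cG=W_1\cG$ on $\cQ_1$, let $W_{j+1,ex}\cG$ correspond to $W_j\cG$. Let $W_{j+1}\cG$ and $\cG^{(j)}$ be its restrictions to $t_{j+1}\ne0$ and to $t_{j+1}=0$. The functor $W=W_N$ is t-exact. The sheaf $\pi_!\cG$ has a functorial filtration starting with $\pi_!W\cG$, whose other quotients are the $\pi_!\cG^{(j)}$.

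Let $\tau$ replace $V$ by $V(x)$ and translate $J$ by $\cO(px)$. It is a closed embedding of each of these stacks into itself. The functor $\tau_*$ preserves $\D^W$ and commutes with direct images, hence with the whole construction.

\sssec{} Define an operation $\Phi$ on sheaves over the stack of pairs $(V,\xi:B\to V)$, where $B$ is a line bundle. Restrict to the locus where $\xi\ne0$ has a zero divisor $\Delta$ of given degree. This locus is $\Ext(V/B',B')$, with $B'=B(\Delta)$. Apply the Fourier transform, shifted by the relative dimension of this stack. The result lives on the triples $(\Delta,\ V/B',\ \xi':B'\Omega^{-1}\to V/B')$.

Fixing the degrees of the zeros of the $t_i$ stratifies $\cQ_j$. On a stratum $V$ has a flag of subbundles with $V_i/V_{i-1}=B_i=\Omega^{N-i}(D_i)$. By (\cite{G1}, Proposition~4.13 and Lemma~5.3), over this stratum $W_{j+1,ex}\cG$ is supported where $0\le D_1\le\cdots\le D_j$ and $t_{j+1}$ comes from a map $\xi:B_j\Omega^{-1}\to V/V_j$. There it equals $\psi\otimes\Phi^j\cG[\dimrel]$. Here $\psi$ is the Whittaker character, and $\dimrel$ is the dimension of the stack of iterated extensions. In the same way $W\cG$ is given by $\Phi^N\cG$.

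\sssec{} Let $\Vac$ be the $!$-extension of $\psi[\dim]$ from the stratum $D_1=\cdots=D_N=0$, placed at $\Omega^{p^2}\in J$. Then $\LL\pi_!\Vac\approx\cO$. We use the Casselman--Shalika formula of \cite{FGV}. The Hecke transform of $\Vac$ by upper modifications of highest weights $\mu_y$, at distinct points $y$, is the clean extension of $\psi[\dim]$ from the locus $D_i=\sum_y\mu_{y,N+1-i}\,y$.

\ssec{The main term}

\sssec{} Let $\Sh_p(B)$ be the image of $\psi[\chi(B,L)]$ from the stack of points of $\cS_p$ with a map $\xi:B\to L$, under the map recording $(V,\xi,\det L)$. For $d\ge0$ let $\cJ_d$ be the restriction of $\Sh_p(\Omega^{N-1})$ to the part of $\cQ_1$ where $\deg L=d+\deg\Omega^{p^2}$.

\begin{Lm}\label{Lm_unfold}
The sheaf $\Phi\Sh_p(B)$ is supported where $\xi'$ has no zeros. The sheaf $\Phi^2\Sh_p(B)$ is $\Sh_{p-1}(B'\Omega^{-2})[p\deg\Delta]$, translated on $J$ by $B'$.
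\end{Lm}
\begin{proof}
Put $\bar L=L/B'$. Given $B'\subset L$ and the extension $V/B'$ of $L\Omega^{-1}$ by $\bar L$, the choices of $V$ form a torsor under $\Ext(L\Omega^{-1},B')$. Integration over it forces $\xi'$ to lift the inclusion $B'\Omega^{-1}\subset L\Omega^{-1}$. The cokernel $\bar V$ of $\xi'$ is then a point of $\cS_{p-1}$. By additivity of the trace, the remaining phase is that of $\bar V$.

The class of $V/B'$ in $\Ext(\bar V,B'\Omega^{-1})$ is pulled back from the class of $L\Omega^{-1}$ in $\Ext(\bar L\Omega^{-1},B'\Omega^{-1})$. In the second Fourier transform, integration over the latter class forces the new section to land in $\bar L$.

Initially the shift is $\chi(B',L)+p\deg\Delta$. The first step adds $\chi(B',\bar L\Omega)-\chi(B',L)$. The second adds $\chi(B',\bar L\Omega^2)-\chi(B',\bar L\Omega)$.
\end{proof}

\sssec{}\label{Ss_stalks} Put $\delta_a=\deg(D_{2a}-D_{2a-2})$, with $D_0=0$. After $2i$ steps Lemma~\ref{Lm_unfold} gives the shift $\sum_{a\le i}(p-a+1)\delta_a$. If $\bar L$ is the remaining bundle of rank $p-i$, then $\chi(B_{2i}\Omega^{-1},\bar L)$ is $d$ minus this sum, up to a constant. We conclude the following.
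\begin{itemize}
\item[(a)] $W\cJ_d$ is supported on the strata with $D_1=D_2\le D_3=D_4\le\cdots$. There it is $\psi[\dimrel+d]$, placed at $\Omega^{p^2}(\sum D_{2a})\in J$.
\item[(b)] $\cJ_d^{(j)}=0$ for $j$ odd.
\item[(c)] For $1\le i<p$, the sheaf $\cJ_d^{(2i)}$ is supported on the analogous strata. There it is $\psi\otimes\Sh_{p-i}[\dimrel+d]$, up to a constant shift and the translation of $J$ by $B_1B_3\cdots B_{2i-1}$.
\end{itemize}

\sssec{} Apply to $\Vac$ the Hecke functor attached to $\wedge^2E^*\otimes\eta^{-1}$ at $d$ moving points. Integrate over $X^d$, take $S_d$-invariants and shift by $[d]$. Call the result $\cV_d\in\D(\cQ_N)$. By (L1),
\begin{equation}\label{eq_Vd}
\LL(\pi_!\cV_d[d])\approx\Sym^d\big(\RG(\wedge^2E^*\otimes\eta^{-1})[2]\big).
\end{equation}
The next lemma is a universal form of the case $d=d'$ of (\cite{L1}, Theorem~2.1.2).

\begin{Lm}\label{Lm_IC}
One has $W\cJ_d\cong\cV_d$. The space $\Hom(\tau_*\cV_d,\cV_{d+p}[p])$ has dimension at most one.
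\end{Lm}
\begin{proof}
1) The representation $\Sym^n(\wedge^2)$ is the multiplicity free sum of those with highest weights $(a_1,a_1,\ldots,a_p,a_p)$, where $a_1\ge\cdots\ge a_p\ge0$ and $\sum a_i=n$. So by the Casselman--Shalika formula, $\cV_d$ has the same stalks as $W\cJ_d$.

A stratum in (a) has dimension $\dimrel+\sum\delta_a$. We have $\sum\delta_a<d$ except on the stratum $\cQ^\circ$ with $D_{N-2}=0$, which is open in the support. So outside $\cQ^\circ$ both sheaves have $*$-restrictions in negative perverse degrees. Verdier duality preserves $\cV_d$ up to inverting $\psi$. Hence $\cV_d$ is an intermediate extension from $\cQ^\circ$.

It is also the intermediate extension from the locus where $D_N$ is reduced, because Hecke kernels are locally acyclic over $X^d$ and $X^d\to X^{(d)}$ is finite. A point of this locus comes from exactly one modification, the one with $V_0/V_{N-2}=(V/V_{N-2})(-D_N)$. The group $S_d$ introduces no sign, since the Grassmannian attached to $\wedge^2$ has even dimension. Thus $\cV_d=\on{IC}(\cQ^\circ,\psi)$.

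\smallskip
2) We claim that $W\cJ_d\in\D^{\ge0}$. Consider the smooth stack of $(L,L',t_1:\Omega^{N-1}\hook L)$, with $\deg L$ as in $\cJ_d$ and $\deg L'=\deg L\Omega^{-1}$. It is affine over $\cQ_1$ via $V=L\oplus L'$. So the $!$-image $\cJ'$ of its constant perverse sheaf lies in $\D^{\ge0}$.

By orthogonality, $\cJ'$ is the integral of $\psi(\langle e,\phi\rangle)[\chi(\Omega^{N-1},L)]$, where $e\in\Ext(L',L)$ is the class of $V$ and $\phi:L\to L'\Omega$. The open locus where $\phi$ is invertible gives $\cJ_d$. On a stratum of its complement, let $V'\subsetneq V$ be the preimage of the saturation of $\phi(L)\Omega^{-1}\subset L'$. Then $t_1$ lands in $V'$, and the phase depends only on data on $V'$.

So this stratum contributes a sheaf of the following kind. It is the $!$-image from $\{V'\subset V,\ \xi:B\to V'\}$ of a sheaf pulled back from $\{V',\xi,V/V'\}$. Applying $\Phi$ and integrating over $\Ext(V/V',B')$ forces $\xi'$ into $V'/B'$. We get a sheaf of the same kind, with $V'$ of smaller rank. When $V'=0$ we have $\xi=0$, and the next $\Phi$ gives zero. Hence $W\cJ_d=W\cJ'\in\D^{\ge0}$.

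\smallskip
3) By 1) and 2), $W\cJ_d$ is perverse and surjects onto $\cV_d$. All stalks of the kernel have Euler characteristic zero, so the kernel vanishes.

\smallskip
4) By duality, the space in the statement is $\Hom(\tau^*\cV_{d+p}[-p],\cV_d)$ for the inverse character. The source has the same stalks as $\cV_d$. So it lies in $\D^{\le0}$ and has generic rank one on $\cQ^\circ$. A map from it to the simple perverse sheaf $\cV_d$ is determined by its restriction to a dense open part of $\cQ^\circ$.
\end{proof}

\ssec{Passing to the limit}

\sssec{} Up to a constant shift, $\cJ_d[d]$ is the image of $\psi\otimes\omega$. The closed embedding given by $L\mapsto L(x)$ therefore yields Gysin maps $\gamma_d:\tau_*\cJ_d[d]\to\cJ_{d+p}[d+p]$.

Fix $d\in\ZZ$ and set $d_k=d+pk$. Over a quasi-compact open of $\cS_p$, the nonzero maps $\Omega^{N-1}\to L(kx)$ form, for $k\gg0$, a punctured vector bundle of growing rank. So the part $\Sh_p^d$ of $\Sh_p$ with $\deg L=d+\deg\Omega^{p^2}$ satisfies
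$$
\Sh_p^d\approx\colim_k\ \tau_*^{-k}\pi_!\cJ_{d_k}[d_k].
$$

\begin{Lm}\label{Lm_deg}
For $1\le i<p$ the sheaf $\colim_k\tau_*^{-k}\pi_!\cJ^{(2i)}_{d_k}[d_k]$ is anti-tempered.
\end{Lm}
\begin{proof}
For $e\in\ZZ$, replace the $k$-th sheaf by its $!$-extension from the open locus where $t_{2i}$ has at most $2(e+ik)$ zeros. These loci are compatible with $\tau$, and exhaust $\cQ_{2i}$ as $e\to\infty$. Interchanging colimits, we may fix $e$. Then $\deg D_{2i}\le e+ik$ on the strata in (c).

Stratify the space of divisors further by multiplicities. Each piece is a finite quotient of the complement $\mathring X^I$ of the diagonals in $X^I$, with $|I|\le e+ik$. Over it, the Whittaker sheaf of rank $2i$ is a direct summand of a family of Hecke transforms of the vacuum. This follows from Lemma~\ref{Lm_IC} for $\GL_{2i}$ and the Casselman--Shalika formula.

So by (c), (L1) and (L2), after $\Psi_0\LL$ each piece contributes a direct summand of the spectral Eisenstein series of
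$$
\RG_c\big(\mathring X^I,\boxtimes_{a\in I}R_a\big)\otimes\Psi_0\LL(\Sh_{p-i})[2d_k],
$$
up to a line bundle and a constant shift. Here the $R_a$ are tautological local systems attached to representations of $\GL_{2i}\times\Gm$.

The first factor lies in degrees $\le2|I|$, by excision and induction on $|I|$. The second is bounded above by the induction on $p$. The spectral Eisenstein series has bounded amplitude. So the $k$-th term lies in degrees $\le2(e+ik)-2d_k+C$, with $C$ independent of $k$. This tends to $-\infty$, since $i<p$.
\end{proof}

\sssec{Proof of Proposition~\ref{Pp_coarse}} By (b) and Lemmas~\ref{Lm_IC} and \ref{Lm_deg},
\begin{equation}\label{eq_colim}
\Psi_0\LL(\Sh_p^d)\approx\colim_k\ \Psi_0\LL\big(\tau_*^{-k}\pi_!\cV_{d_k}[d_k]\big),
\end{equation}
with transition maps $W\gamma_{d_k}$. These are nonzero for $k\gg0$. Otherwise $\Sh_p^d$ would be anti-tempered. By Theorem~\ref{Th_theta}, so would be $F_{2p,2p+1}(\Sh_p^d)$, as $\iota_*$ commutes with $\Psi_0$. But by Lemma~\ref{Lm_Gan} this is a nonzero direct summand of the complete object $\cP_{p,p+1}$.

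On the other hand, $\LS^{\Sp}_{2p}$ is the open part of $\Tot\RG(\wedge^2E\otimes\eta)$ where the Pfaffian at $x$ is invertible. This Pfaffian is a section of $\det E_x\otimes\eta_x^p$, and tensoring by this line bundle is $\tau_*^{-1}$. By (\ref{eq_Vd}), the weight $d$ part of $\Psi_0\cL_p^{\Sp}$ is thus a colimit of the same terms as in (\ref{eq_colim}), under multiplication by the Pfaffian. This weight space is nonzero, since $\Gm$ acts freely on symplectic forms.

Multiplication by the Pfaffian is composed of the map of representations $\det\to(\wedge^2)^{\otimes p}$ at $x$, the Gysin map of $(x,\ldots,x)\in X^p$, and symmetrization. All three are defined for Hecke transforms on $\cQ_N$. So it comes from maps $\tau_*\cV_{d_k}\to\cV_{d_k+p}[p]$, which must be nonzero for $k\gg0$. By Lemma~\ref{Lm_IC} they are proportional to $W\gamma_{d_k}$. The two colimits are therefore isomorphic. \qed

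\section{Proof of Theorems~\ref{Th_Sh} and \ref{Th_main}}\label{S_end}

\sssec{} On $\LS^{\Sp}_{2p}$ one has $\det E=\eta^{-p}$. So any twist of $\cL_p^{\Sp}$ is given by a power of $\langle\eta,\Omega^{1/2}\rangle$. By Proposition~\ref{Pp_coarse} and (\ref{eq_bdd}), there is a shifted twist $\cL$ of $\cL_p^{\Sp}$ and a triangle
$$
\LL(\Sh_p)\to\cL\to\cK
$$
in $\IndCoh(\LS_{2p}\times J^\natural)$ with $\Psi_0\cK=0$.

Apply $\Psi\iota_*$. The first term becomes complete, by Theorem~\ref{Th_theta}, Lemma~\ref{Lm_Gan} and Proposition~\ref{Pp_complete}. So does the second, as $\iota_*\cL$ is bounded below. Hence $\Psi\iota_*\cK$ is both complete and anti-tempered, so it vanishes. Corollary~\ref{Cor_cons} gives $\Psi\AI_{2p,2p}\cK=0$ and $\Psi\cK=0$. This proves Theorem~\ref{Th_Sh}. \qed

\sssec{} By Theorem~\ref{Th_theta} and Lemma~\ref{Lm_Gan}, Theorem~\ref{Th_main} is reduced to the vanishing of $\Psi\AI_{2p,N}\cK$. We have just proved it for $N\le2p+1$. In general it does not follow formally from $\Psi\cK=0$, because $\Psi\AI$ need not factor through $\Psi$.

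By repeated use of Proposition~\ref{Pp_colim}~i), it suffices to show that $G(\cK)=0$ for
$$
G=\Psi\circ\iota_*\circ\Eis_{k_1}\circ\cdots\circ\Eis_{k_{N-2p-1}},
$$
possibly with twists inserted. The twists do not affect the argument below. We fix the component of $J$, that is, $\deg L$.

\begin{Lm}\label{Lm_last}
The object $G(\Sh_p)$ is holonomic.
\end{Lm}
\begin{proof}
Use (L2), Theorem~\ref{Th_theta} and Lemma~\ref{Lm_integral}. On each component, $G(\Sh_p)$ is a shift of the integral of $\psi$ over the following data: $V\in\cS_p$, a flag $V\subset\cdots\subset V^+$ with prescribed line bundles as quotients, and $f:V^+\to M$.

Fix $a=f|_L$ and $Q=V^+/L$ with its flag. The remaining data form the linear stack attached to $\RHom(Q,\on{Cone}a)$, and the phase is linear on it. Suppose $\ker a\ne0$. Then the phase is nonzero on the image of $\on{Ext}^1(Q,\ker a)$, because this space surjects onto $\on{Ext}^1(L\Omega^{-1},\ker a)$. So only injective $a$ contribute. That locus is of finite type over $\Bun_N$, with unipotent relative stabilizers, so its direct image is locally bounded.
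\end{proof}

\sssec{End of the proof of Theorem~\ref{Th_main}} Let $\cC$ be compact, and put $T(-)=\RHom(\cC,G(-))$. By \cite{DG1}, $\cC$ is the $!$-extension of a bounded complex from a quasi-compact open. So $T(\Sh_p)$ is bounded below by Lemma~\ref{Lm_last}. The complex $T(\cL)$ is bounded below too, since $\LL\cC$ is coherent, and $\iota_*$ and $\Eis_k$ preserve bounded below objects. Hence $T(\cK)$ is bounded below.

The coefficients $c_1,\ldots,c_{2p}$ of the characteristic polynomial define natural transformations $\Id[-2i]\to\Id$ of $\IndCoh(\LS_{2p})$. An object has nilpotent singular support exactly when they act on it locally nilpotently (\cite{AG}, Sections~10--12). Set $\cK_0=\cK$ and
$$
\cK_i=\on{Cone}(c_i:\cK_{i-1}[-2i]\to\cK_{i-1}).
$$
Then $\cK_{2p}$ has nilpotent singular support and is killed by $\Psi$. So it is zero.

If $T(\cK)$ were nonzero, its lowest cohomology group would survive in each $T(\cK_i)$, because $2i\ge2$. Thus $T(\cK)=0$ for every compact $\cC$, and $G(\cK)=0$. \qed

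\end{document}
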